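\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}

\title{On the Boltzmann Equation for Parallel Hard Cubes:\\
Local Conservation Laws and\\ Global Weak Solutions in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Boltzmann equation for a gas of parallel, non-rotating hard cubes. In every dimension $d\ge2$, and for all data of finite mass, energy and entropy, we construct global renormalized solutions that conserve mass, momentum and energy locally, with no defect. In the plane we prove more. If two marginals of the datum are bounded by integrable functions of velocity, the gain and loss terms are integrable over all of space-time, so the equation holds without renormalization. Under slightly stronger bounds, satisfied by all Schwartz data, the $H$-theorem holds with equality. No smallness or symmetry is assumed. The main ingredient is a scale-invariant bound on the total number of collisions, which combines a family of one-dimensional interaction functionals with the entropy dissipation.
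\end{abstract}

\tableofcontents

\section{Introduction}

The Boltzmann equation
\begin{equation}\label{B}\tag{B}
\partial_tf+v\cdot\nabla_xf=Q^+(f)-Q^-(f),\qquad f|_{t=0}=f_0,
\end{equation}
governs the density $f(t,x,v)\ge0$ of a dilute gas, with $x,v\in\R^d$. In this article the molecules are identical cubes whose faces stay parallel to the coordinate hyperplanes. When two of them touch along a face normal to $e_i$, they exchange the $i$-th components of their velocities. If $(v^{(i)},w^{(i)})$ denotes the pair obtained from $(v,w)$ by this exchange, the formal Boltzmann--Grad limit is \eqref{B} with
\begin{equation}\label{Qdef}
\begin{aligned}
Q^+(f)&=\sum_{i=1}^d\int_{\R^d}|v_i-w_i|\,f(v^{(i)})f(w^{(i)})\,dw,\\
Q^-(f)&=f\,\nu(f),\qquad \nu(f)=\sum_{i=1}^d\int_{\R^d}|v_i-w_i|\,f(w)\,dw .
\end{aligned}
\end{equation}
This mechanical system has long been used in statistical physics \cite{FRKS,HHB}. With four velocities in the plane it is the particle system associated with the Broadwell model \cite{Uch}. Its collision operator is quadratic and local in $x$, and it has the same scaling as that of hard spheres.

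For large data, the global theory of the Boltzmann equation rests on the renormalized solutions of DiPerna and Lions \cite{DL89,DL91}. Three questions about them have remained open in two or more space dimensions; see the review \cite{Vil}.
\begin{enumerate}
\item[(Q1)] Are momentum and energy locally conserved? In general the momentum equation is known only up to a matrix-valued defect measure \cite{LM}, and the energy satisfies a global inequality.
\item[(Q2)] Are $Q^\pm(f)$ integrable, at least for nice data, so that \eqref{B} holds in the sense of distributions?
\item[(Q3)] Does the $H$-theorem hold with equality?
\end{enumerate}

The available positive results depend on an extra mechanism. In one space dimension, the interaction functional of Bony \cite{Bony} led Cercignani \cite{Cer} to weak solutions that conserve energy, and later gave strong solutions under conditions on the kernel \cite{BCP,Wyn}. Conservation laws are accessible when the Pauli principle bounds $f$ \cite{Dol}, or when collisions are delocalized \cite{CCG}. In the plane, Chen, Denlinger and Pavlovi\'c \cite{CDP} obtain large global solutions for the constant kernel by perturbing moving Maxwellians. The recent preprint \cite{OAI} constructs one particular datum for hard spheres with two distinct solutions, both locally conservative and with integrable collision terms. For general data in higher dimensions, Serre's compensated integrability \cite{Ser} gains only the power $1/d$ of the density, whereas (Q2) asks for a full power.

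The purpose of this article is to answer these questions for the operator \eqref{Qdef}: (Q1) in every dimension, and (Q2) and (Q3) in the plane. To our knowledge, these are the first such results for arbitrarily large data, without symmetry, for a classical Boltzmann operator that is local in $x$ in dimension $d\ge2$. The proofs use collision invariants that are special to cubes. They do not settle (Q1)--(Q3) for hard spheres, and we make no claim about uniqueness or smoothness.

\subsection{Notation and statement of the main results}

We write $\T=\partial_t+v\cdot\nabla_x$, $Q=Q^+-Q^-$ and $g^\#(t,x,v)=g(t,x+tv,v)$. The norm $\|\cdot\|_1$ is the $L^1$ norm in all variables. The space $L^1_\loc$ consists of the functions integrable on bounded subsets of $[0,\infty)\times\R^{2d}$. For $1\le j\le d$, the marginal $P_jg(y,u)$ of a function $g(x,v)$ is obtained by setting $(x_j,v_j)=(y,u)$ and integrating out the other $2d-2$ variables.

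Put
\[
a=f(v)f(w),\qquad b_i=f(v^{(i)})f(w^{(i)}),\qquad e(a,b)=(b-a)\log\frac ba ,
\]
with $e(0,0)=0$, and $e=+\infty$ when exactly one argument vanishes. The entropy and its dissipation are
\[
H(f)=\iint f\log f\,dx\,dv,\qquad D(f)=\frac14\sum_i\iint|v_i-w_i|\,e(a,b_i)\,dv\,dw .
\]

\begin{hyp}\label{H1}
The datum satisfies $f_0\ge0$ and $(1+|x|^2+|v|^2+|\log f_0|)f_0\in L^1(\R^{2d})$.
\end{hyp}

We denote its mass, and its entropy relative to $G=e^{-|x|^2-|v|^2}$, by
\[
N=\|f_0\|_1,\qquad \Hc=\iint f_0\,\big(\log f_0+|x|^2+|v|^2-1\big)\,dx\,dv+\pi^d .
\]

\begin{definition}
A nonnegative $f\in C([0,\infty);L^1(\R^{2d}))$ with $f(0)=f_0$ is a \emph{renormalized solution} of \eqref{B} if $Q^\pm(f)/(1+f)\in L^1_\loc$ and
\[
\T\beta(f)=\beta'(f)Q(f)
\]
in the sense of distributions, for every $\beta\in C^1([0,\infty))$ such that $(1+k)|\beta'(k)|$ is bounded.
\end{definition}

The scattering in \eqref{Qdef} is concentrated on finitely many directions, so the existence theorem of \cite{DL89} does not apply as stated. Our first result includes existence.

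\begin{thm}\label{thm1}
Let $d\ge2$ and assume Hypothesis \ref{H1}. Then \eqref{B} has a renormalized solution $f$ with the following properties.
\begin{enumerate}
\item $P_jf^\#(t)=P_jf_0$ for all $j$ and all $t\ge0$. In particular the total mass, momentum and energy are constant.
\item $|v|^3f$ is integrable on $(0,\infty)\times\{|x|\le R\}\times\R^d$ for every $R$, and
\begin{equation}\label{local}
\partial_t\int\xi(v)f\,dv+\Div_x\int v\,\xi(v)f\,dv=0
\end{equation}
in the sense of distributions, for $\xi=1,v_1,\dots,v_d,|v|^2$.
\item For all $t\ge0$, $f(t)\log f(t)\in L^1$ and $H(f(t))+\int_0^t\!\int D(f)\,dx\,ds\le H(f_0)$.
\end{enumerate}
\end{thm}

In the plane we impose one further condition.

\begin{hyp}\label{H2}
The dimension is $d=2$, and there are $m_1,m_2\in L^1(\R)$ such that $P_jf_0(y,u)\le m_j(u)$ almost everywhere, for $j=1,2$. We set $M=\|m_1\|_1+\|m_2\|_1$.
\end{hyp}

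The number $M$ bounds the optical thickness of the gas along the two axes. It is invariant under the scaling $f\mapsto\lambda f(\lambda t,\lambda x,v)$ of the equation, and it may be arbitrarily large. Our main result is the following.

\begin{thm}\label{thm2}
Assume Hypotheses \ref{H1} and \ref{H2}. Then the solution in Theorem \ref{thm1} can be chosen so that
\begin{equation}\label{main}
\int_0^\infty\!\!\iint Q^\pm(f)\,dx\,dv\,dt\le 2MN+(1+4M^2)\,\Hc .
\end{equation}
It solves \eqref{B} in the sense of distributions, and $f^\#(t)$ converges in $L^1(\R^4)$ as $t\to\infty$.

If moreover $\int(m_j^p+m_j^{1/p})\,du<\infty$ for some $p>1$ and $j=1,2$, then
\begin{equation}\label{Heq}
H(f(t))+\int_0^t\!\!\int D(f)\,dx\,ds=H(f_0)\qquad\text{for all }t\ge0 .
\end{equation}
\end{thm}

\begin{remark}
All the conditions on the marginals hold if $f_0\le C(1+|x|)^{-k}(1+|v|)^{-2k}$ for some $k>1$ and some $C$. Theorem \ref{thm2} therefore covers every nonnegative Schwartz datum.
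\end{remark}

\begin{remark}
Hypothesis \ref{H1} alone does not make the collision terms of a renormalized solution integrable. Every product $f=\phi(x_1-tv_1,v_1)\,\psi(x_2-tv_2,v_2)$ satisfies $\T f=0$ and $Q^+(f)=Q^-(f)$. Take $\phi$ Gaussian and $\psi(y,u)=(y^2+u^2)^{-3/4}\1_{y^2+u^2<1}$. Then Hypothesis \ref{H1} holds, but $\int Q^\pm(f)\,dv\gtrsim|x_2|^{-1}$ near $x_2=0$, locally uniformly in $(t,x_1)$.
\end{remark}

\subsection{Outline of the one-dimensional theory}

We recall why (Q2) is accessible when $f$ depends on a single space variable $y$, with corresponding velocity component $u$. The functional
\[
\int\sgn(y-y')\,(u-u')\,f(t,y,v)f(t,y',v')\,dv\,dv'\,dy\,dy'
\]
is bounded in terms of mass and energy. Collisions leave it unchanged, because they conserve mass and momentum at each point. Transport increases it at a rate proportional to $\int(u-u')^2f(t,y,v)f(t,y,v')$. This gives a space-time bound on a quadratic quantity evaluated at a single point. Combined with the entropy dissipation, it controls the collision terms \cite{Bony,Cer}. In higher dimensions the derivative of the analogous kernel is no longer a Dirac mass, and the argument stops.

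\subsection{Overview of the article}

For cubes, every function of a single velocity component is a collision invariant. Hence each marginal $P_jf$ moves by one-dimensional free transport. This rules out any loss of energy at large velocities, and answers (Q1) once solutions have been constructed.

In the plane, fix $v_1$ and the value of $x_1-tv_1$. The particles with these two labels form a one-dimensional gas in the variables $(x_2,v_2)$, which we call a \emph{row}. \emph{Columns} are defined symmetrically. The mass of each row is conserved, and is bounded under Hypothesis \ref{H2}. For the Broadwell model the corresponding conservation laws were used by Bressan and Fonte \cite{BF} to constrain blow-up.

In Section \ref{sec:int} we apply an interaction functional to each row. Two obstacles appear. First, the functional is changed by collisions, so the estimate contains the unknown $\|Q\|_1$. Second, it controls the wrong products. A collision involves the four corners of a rectangle in velocity space. The functional sees products of \emph{adjacent} corners, while $Q^\pm$ contains products of \emph{opposite} corners.

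The entropy dissipation removes both obstacles. It allows us to replace the two opposite products by their geometric mean, which is also the geometric mean of the two row products. It also bounds $\|Q\|_1$ by a multiple of the square root of $\|Q^\pm\|_1$. Since $\|Q\|_1$ enters the row estimate linearly, the bound closes for any value of $M$.

Section \ref{sec:pre} collects basic facts. Section \ref{sec:app} constructs approximations and proves \eqref{main} for them. Section \ref{sec:cpt} establishes compactness, and Section \ref{sec:proof} proves the two theorems. The passage to the limit follows DiPerna and Lions \cite{DL89} and the two-step renormalization of Lions \cite{Lions}. We dominate the gain term by the absolutely continuous part of the limiting dissipation, as in \cite[Section 7]{PS}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic properties of the collision operator}

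The map $\Sigma_i(v,w)=(v^{(i)},w^{(i)})$ is a linear involution of $\R^{2d}$. It preserves Lebesgue measure and $|v_i-w_i|$, and it commutes with $(v,w)\mapsto(w,v)$. Let $\theta_i(v,w)\in[0,1]$ be weights invariant under these two maps. Define $Q_\theta^\pm$, $Q_\theta$ and $D_\theta$ by replacing $|v_i-w_i|$ with $\theta_i|v_i-w_i|$. If $Q_\theta^-\in L^1(\R^d_v)$ and $\varphi$ is bounded, then $\int Q^+_\theta\,dv=\int Q^-_\theta\,dv$ and
\begin{equation}\label{sym}
\int Q_\theta\,\varphi\,dv=-\frac14\sum_i\iint\theta_i|v_i-w_i|\,(b_i-a)\,\Delta_i\varphi\,dv\,dw,
\end{equation}
where $\Delta_i\varphi=\varphi(v^{(i)})+\varphi(w^{(i)})-\varphi(v)-\varphi(w)$. Note that $\Delta_i\varphi=0$ for all $i$ whenever $\varphi$ depends on only one component of $v$.

We will use the elementary inequalities
\begin{equation}\label{elem}
4(\sqrt b-\sqrt a)^2\le e(a,b),\qquad b\le\Lambda a+\frac{e(a,b)}{\log\Lambda}\quad(\Lambda>1).
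\end{equation}
The second gives Arkeryd's bound \cite{Ark},
\begin{equation}\label{ark}
Q^+_\theta\le\Lambda Q_\theta^-+\frac{\delta_\theta}{\log\Lambda},\qquad
\delta_\theta=\sum_i\int\theta_i|v_i-w_i|\,e(a,b_i)\,dw,\qquad \int\delta_\theta\,dv=4D_\theta .
\end{equation}

\subsection{Free transport}

For $q\in L^1_\loc$, we say that $g$ solves $\T g=q$ with datum $g_0$ if
\[
g^\#(t)=g_0+\int_0^tq^\#(s)\,ds .
\]
The equation then holds in the sense of distributions. By the chain rule along characteristics, $\T\beta(g)=\beta'(g)q$ for Lipschitz $\beta\in C^1$, and $\T(g\wedge K)=\1_{g<K}\,q$.

We also need the $L^1$ velocity averaging lemma.

\begin{lem}[\cite{GLPS,DL89}]\label{avg}
Suppose that $\{g_n\}$ and $\{\T g_n\}$ are relatively weakly compact in $L^1_\loc$. Then for every bounded, compactly supported $\varphi(v)$, the sequence $\int g_n\varphi\,dv$ is relatively compact in $L^1_\loc((0,\infty)\times\R^d)$.
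\end{lem}

\section{Interaction Estimates}\label{sec:int}

The first lemma is a variant of Bony's estimate which allows a source.

\begin{lem}\label{oneD}
Let $h(t,y,u)\ge0$ solve $\partial_th+u\,\partial_yh=q$ on $(0,T)\times\R^2$. Assume that $q\in L^1$ and that $\|h(t)\|_1\le m$ for all $t$. Then
\[
\int_0^T\!\!\iiint|u-u'|\,h(t,y,u)\,h(t,y,u')\,du\,du'\,dy\,dt\le m^2+m\|q\|_1 .
\]
\end{lem}

\begin{proof}
We may multiply $h$ and $q$ by $\1_{|u|\le R}$. By monotone convergence, it therefore suffices to treat bounded $u$ and finite $T$. Let $\zeta_\epsilon\ge0$ be an even mollifier on $\R$, and put $S_\epsilon=\zeta_\epsilon*\sgn$, so that $|S_\epsilon|\le1$ and $S_\epsilon'=2\zeta_\epsilon$. Define
\[
V(t)=\int S_\epsilon(y-y')\sgn(u-u')\,h(t,y,u)\,h(t,y',u')\,dy\,du\,dy'\,du' .
\]
Then $|V|\le m^2$. Writing $V$ in terms of $h^\#$ shows that it is absolutely continuous, with
\[
V'(t)\ge2\int|u-u'|\,\zeta_\epsilon(y-y')\,h(t,y,u)\,h(t,y',u')\,dy\,du\,dy'\,du'-2m\|q(t)\|_1 .
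\]
Integration in time gives
\[
\int_0^T\!\!\iiint|u-u'|\,h(t,y,u)\,(\zeta_\epsilon*_yh)(t,y,u')\,du\,du'\,dy\,dt\le m^2+m\|q\|_1 .
\]
Along a sequence $\epsilon\to0$ we have $\zeta_\epsilon*_yh\to h$ almost everywhere, and Fatou's lemma finishes the proof.
\end{proof}

For the rest of this section $d=2$. Then $b_1=b_2=:b$, and
\[
a=f(v_1,v_2)f(w_1,w_2),\qquad b=f(w_1,v_2)f(v_1,w_2).
\]
Introduce the row and column products
\begin{align*}
A_1&=f(v_1,v_2)f(v_1,w_2),& B_1&=f(w_1,v_2)f(w_1,w_2),\\
A_2&=f(v_1,v_2)f(w_1,v_2),& B_2&=f(v_1,w_2)f(w_1,w_2).
\end{align*}
They are related to the collision products by
\begin{equation}\label{corner}
ab=A_1B_1=A_2B_2 .
\end{equation}
On $(0,T)\times\R^2_x\times\R^2_v\times\R^2_w$ define the measures
\[
d\pi_1=|v_2-w_2|\,dt\,dx\,dv\,dw,\qquad d\pi_2=|v_1-w_1|\,dt\,dx\,dv\,dw .
\]
Their sum $\pi=\pi_1+\pi_2$ is the measure that appears in the collision integrals.

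\begin{prop}\label{rows}
Let $T\le\infty$, and let $f\ge0$ solve $\T f=q$ with datum $f_0\in L^1$ and source $q\in L^1((0,T)\times\R^4)$. Assume that $P_jf^\#(t)=P_jf_0\le m_j(u)$ for all $t$ and $j=1,2$. Let $0\le\eta<\frac12$ and $p=\frac{1+2\eta}{1-2\eta}$. Then for $j=1,2$,
\begin{equation}\label{roweta}
\int A_j^{\frac12+\eta}B_j^{\frac12-\eta}\,d\pi_j\le\Big(\int m_j^p\Big)^{\frac12-\eta}\Big(\int m_j^{1/p}\Big)^{\frac12+\eta}\big(\|f_0\|_1+\|q\|_1\big),
\end{equation}
and the same holds with $A_j$ and $B_j$ exchanged. In particular,
\begin{equation}\label{geo}
\int\sqrt{ab}\;d\pi\le\big(\|m_1\|_1+\|m_2\|_1\big)\big(\|f_0\|_1+\|q\|_1\big).
\end{equation}
\end{prop}

\begin{proof}
By symmetry we take $j=1$. For $(c,v_1)\in\R^2$ consider the row
\[
h(t,y,u)=f\big(t,(c+tv_1,y),(v_1,u)\big),
\]
and define $q_{c,v_1}$ from $q$ in the same way. By Fubini's theorem, for almost every $(c,v_1)$ the function $h$ solves $\partial_th+u\,\partial_yh=q_{c,v_1}\in L^1$. Its mass is constant and equal to $P_1f_0(c,v_1)\le m_1(v_1)$.

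Apply Lemma \ref{oneD}, integrate in $c$, and substitute $x_1=c+tv_1$. This gives
\begin{equation}\label{Y}
Y(v_1):=\int|v_2-w_2|\,A_1\,dt\,dx\,dv_2\,dw_2\le m_1(v_1)\,r(v_1),
\end{equation}
where
\[
r(v_1)=\int\big(P_1f_0(c,v_1)+\|q_{c,v_1}\|_1\big)\,dc,\qquad \|r\|_1=\|f_0\|_1+\|q\|_1 .
\]
The function $A_1$ does not depend on $w_1$, and $B_1$ is the same function with $w_1$ in place of $v_1$. H\"older's inequality in $(t,x,v_2,w_2)$, at fixed $(v_1,w_1)$, therefore yields
\[
\int A_1^{\frac12+\eta}B_1^{\frac12-\eta}\,d\pi_1\le\int Y(v_1)^{\frac12+\eta}\,dv_1\int Y(w_1)^{\frac12-\eta}\,dw_1 .
\]
For $0<\vartheta<1$, the bound \eqref{Y} and H\"older's inequality give
\[
\int Y^\vartheta\le\Big(\int m_1^{\vartheta/(1-\vartheta)}\Big)^{1-\vartheta}\|r\|_1^\vartheta .
\]
Taking $\vartheta=\frac12\pm\eta$ proves \eqref{roweta}. Exchanging $v_1$ and $w_1$ exchanges $A_1$ and $B_1$. Finally, \eqref{geo} is the case $\eta=0$, combined with \eqref{corner} and summed over $j$.
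\end{proof}

\section{Approximating Scheme}\label{sec:app}

Let $d\ge2$, assume Hypothesis \ref{H1}, and let $V_n=[-n,n]^d$. We regularize the datum by
\[
f_0^n=\big(f_0\wedge n+n^{-1}G\big)\1_{V_n}(v)\le f_0+n^{-1}G .
\]
The inequality
\begin{equation}\label{tangent}
k\log k\ge k-k\phi-e^{-\phi}\qquad(k\ge0,\ \phi\in\R)
\end{equation}
and dominated convergence show that $f_0^n\to f_0$ in $L^1((1+|x|^2+|v|^2)\,dx\,dv)$ and that $H(f_0^n)\to H(f_0)$. In particular, the constants $N_n$ and $\Hc_n$ associated with $f_0^n$ converge to $N$ and $\Hc$.

We truncate the collision operator with the symmetric weights
\[
\theta_{n,i}=\Big(1+\tfrac1n\big[f(v)+f(w)+f(v^{(i)})+f(w^{(i)})\big]\Big)^{-1}.
\]
The corresponding quantities from Section \ref{sec:pre} are denoted by $Q_n^\pm$, $Q_n$, $D_n$ and $\delta_n$. When no argument is shown, they are evaluated at the solution $f_n$ below.

\begin{prop}\label{approx}
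For each $n$ there is a global solution $f_n\ge0$ of $\T f_n=Q_n(f_n)$ with datum $f_0^n$, supported in $\{v\in V_n\}$. Its collision terms $Q_n^\pm$ belong to $L^1((0,T)\times\R^{2d})$ for all $T<\infty$. For all $t\ge0$,
\begin{gather}
P_jf_n^\#(t)=P_jf_0^n,\label{margn}\\
H(f_n(t))+\int_0^t\!\!\int D_n\,dx\,ds=H(f_0^n).\label{Hn}
\end{gather}
Moreover, with $C$ independent of $n$ and $t$,
\begin{equation}\label{unif}
\iint\big(1+|x-tv|^2+|v|^2+|\log f_n|\big)f_n(t)\,dx\,dv\le C,\qquad \int_0^\infty\!\!\int D_n\,dx\,dt\le\Hc_n .
\end{equation}
\end{prop}

\begin{proof}
The set $V_n\times V_n$ is invariant under each $\Sigma_i$, so we may work with $v,w\in V_n$. The function
\[
(k_1,k_2,k_3,k_4)\mapsto\frac{k_3k_4-k_1k_2}{1+(k_1+k_2+k_3+k_4)/n}
\]
is globally Lipschitz on $[0,\infty)^4$. Hence $f\mapsto Q_n(f_+)$ is globally Lipschitz on $L^1\cap L^\infty(\R^d\times V_n)$, and Picard iteration gives a global solution which is bounded on bounded time intervals.

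Since $\theta_{n,i}f(w)\le n$, we have $Q_n^-(f_+)\le C_nf_+$. It follows that $f_n\ge0$, that
\[
f_n^\#(t)\ge e^{-C_nt}f_0^n,\qquad\text{and that}\qquad \int Q_n^\pm\,dv\le C_n\int f_n\,dv .
\]

For bounded $\chi$, the function $\chi(x_j-tv_j,v_j)$ is constant along characteristics. At fixed $(t,x)$ it depends only on $v_j$. Thus \eqref{sym} shows that its integral against $f_n(t)$ is constant, which is \eqref{margn}. In particular $\iint(1+|x-tv|^2+|v|^2)f_n(t)$ is constant.

The upper and lower bounds on $f_n$ give $|\log f_n|\le C_{n,T}(1+|x|^2)$ for $t\le T$ and $v\in V_n$. Hence $Q_n^\pm\log f_n$ is integrable, and \eqref{Hn} follows from the chain rule and \eqref{sym}. Finally, apply \eqref{tangent} with $\phi=|x-tv|^2+|v|^2$, for which $\iint e^{-\phi}=\pi^d$. Together with \eqref{Hn}, this gives both bounds in \eqref{unif}.
\end{proof}

We now come to the central estimate. Under Hypothesis \ref{H2}, the marginals of $f_0^n$ are bounded by $m_j(u)+n^{-1}\pi e^{-u^2}$. We let $M_n$ be the sum of the integrals of these two functions, so that $M_n\to M$.

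\begin{prop}\label{count}
Assume Hypotheses \ref{H1} and \ref{H2}. Then
\[
\int_0^\infty\!\!\iint Q_n^\pm\,dx\,dv\,dt\le2M_nN_n+(1+4M_n^2)\,\Hc_n .
\]
\end{prop}

\begin{proof}
Fix $T<\infty$, and form $a$ and $b$ from $f_n$. In the plane the two weights $\theta_{n,1}$ and $\theta_{n,2}$ coincide; call them $\theta_n$. Put
\[
X=\int(a+b)\,\theta_n\,d\pi=2\|Q_n^\pm\|_1<\infty ,
\]
where all integrals are taken over $t\in(0,T)$. By \eqref{elem} and \eqref{unif},
\[
\int(\sqrt a-\sqrt b)^2\,\theta_n\,d\pi\le\Hc_n .
\]
The Cauchy--Schwarz inequality then gives
\[
\|Q_n\|_1\le\int|b-a|\,\theta_n\,d\pi\le\sqrt{2\Hc_nX}.
\]
Now write $a+b=(\sqrt a-\sqrt b)^2+2\sqrt{ab}$, use $\theta_n\le1$, and apply \eqref{geo} with $q=Q_n$. We obtain
\[
X\le\Hc_n+2M_n\big(N_n+\sqrt{2\Hc_nX}\big)\le\Hc_n+2M_nN_n+\tfrac12X+4M_n^2\Hc_n .
\]
Since $X$ is finite, the term $\frac12X$ can be absorbed. Letting $T\to\infty$ completes the proof.
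\end{proof}

\begin{remark}
The proofs of Propositions \ref{rows} and \ref{count} remain valid when $dv$ is replaced by another product measure. With counting measure on $\{\pm1\}^2$ they bound the number of collisions in the planar Broadwell model. They do not give existence for that model, because Lemma \ref{avg} fails there.
\end{remark}

\section{Compactness and Preliminary Renormalization}\label{sec:cpt}

In this section $d\ge2$, and only Hypothesis \ref{H1} is used. We pass to subsequences without changing notation, and $K\ge2$ denotes an integer. Set $\mu_n=\int(1+|v|)f_n\,dv$. By \eqref{unif}, for every $T<\infty$,
\begin{equation}\label{tail}
\lim_{K\to\infty}\ \sup_{n}\ \sup_{t\le T}\iint(1+|v|)\big(f_n-(f_n\wedge K)\1_{|x|+|v|\le K}\big)\,dx\,dv=0 .
\end{equation}

\subsection{Truncated densities and velocity averages}

\begin{lem}\label{trunc}
There exist nonnegative $f,g_K\in C([0,\infty);L^1)$ and $q_K^\pm\in L^1_\loc$ such that, along a subsequence, the following hold.
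\begin{enumerate}
\item $\1_{f_n<K}Q_n^\pm\wto q_K^\pm$ weakly in $L^1_\loc$.
\item For every $t\ge0$, $f_n(t)\wedge K\wto g_K(t)$ and $f_n(t)\wto f(t)$ weakly in $L^1$.
\item $g_K$ solves $\T g_K=q_K^+-q_K^-$ with datum $f_0\wedge K$. As $K\to\infty$, $g_K$ increases to $f$, and converges to it in $C([0,T];L^1)$ for every $T$.
\item If $|\varphi(v)|\le C(1+|v|)$, then $\int f_n\varphi\,dv\to\int f\varphi\,dv$ in $L^1((0,T)\times\R^d)$ for every $T$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\nu(f_n)\le d(1+|v|)\mu_n$, and $\{\mu_n\}$ is equi-integrable by \eqref{tail}. By \eqref{ark},
\begin{equation}\label{dom}
\1_{f_n<K}Q_n^-\le(f_n\wedge K)\,\nu(f_n),\qquad
\1_{f_n<K}Q_n^+\le\Lambda(f_n\wedge K)\,\nu(f_n)+\frac{\delta_n}{\log\Lambda}.
\end{equation}
The sequence $\{\delta_n\}$ is bounded in $L^1$ and $\Lambda$ is arbitrary. Hence both left-hand sides are equi-integrable on bounded sets. The Dunford--Pettis theorem and a diagonal argument give Part 1.

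Next, $f_n\wedge K$ solves $\T(f_n\wedge K)=\1_{f_n<K}Q_n$ with datum $f_0^n\wedge K$. In the integral form of this equation we may pass to the limit at each fixed $t$. Thus $f_n(t)\wedge K$ converges weakly on bounded sets to the solution $g_K(t)$ described in Part 3. By \eqref{tail}, the convergence holds weakly in $L^1$, and $g_K\in C([0,\infty);L^1)$. The functions $g_K$ increase with $K$. Again by \eqref{tail}, they form a Cauchy sequence in $C([0,T];L^1)$, and their limit $f$ satisfies $f_n(t)\wto f(t)$. This proves Parts 2 and 3.

For Part 4, apply Lemma \ref{avg} to $f_n\wedge K$ and $\varphi\1_{|v|\le K}$, and then use \eqref{tail}.
\end{proof}

\subsection{The collision integrals}

By Part 4 we may assume that $\mu_n$ converges almost everywhere. The sets
\[
E_\lambda=\big\{(t,x):\ t+|x|\le\lambda,\ \sup_n\mu_n(t,x)\le\lambda\big\}
\]
then increase to $(0,\infty)\times\R^d$, up to a null set. Let $a_n,b_{n,i}$ be the products formed from $f_n$, and $a,b_i$ those formed from $f$.

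\begin{lem}\label{coll}
For all $\lambda$ and $i$, weakly in $L^1(E_\lambda\times\R^{2d})$,
\[
\theta_{n,i}|v_i-w_i|\,a_n\wto|v_i-w_i|\,a,\qquad \theta_{n,i}|v_i-w_i|\,b_{n,i}\wto|v_i-w_i|\,b_i .
\]
In particular, $Q_n^\pm\wto Q^\pm(f)$ weakly in $L^1(E_\lambda\times\R^d)$.
\end{lem}

\begin{proof}
Let $F_n=(1+|v|)f_n$ and $F_n^K=(1+|v|)(f_n\wedge K)\1_{|v|\le K}$. Since $\mu_n\le\lambda$ on $E_\lambda$,
\[
\|F_n(v)F_n(w)-F_n^K(v)F_n^K(w)\|_{L^1(E_\lambda\times\R^{2d})}\le2\lambda\,\|F_n-F_n^K\|_{L^1(E_\lambda\times\R^d)} .
\]
By \eqref{tail}, the right side tends to zero as $K\to\infty$, uniformly in $n$. For fixed $K$ the truncated products are uniformly bounded and supported in a fixed bounded set. Hence $\{F_n(v)F_n(w)\}$ is relatively weakly compact.

To identify the limit, test against $\1_S(t,x)\varphi(v)\psi(w)$, with $S\subset E_\lambda$ and $\varphi,\psi$ bounded. The result is the integral over $S$ of a product of two velocity averages. Both are uniformly bounded on $S$, and both converge strongly by Lemma \ref{trunc}. Thus
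\[
(1+|v|)(1+|w|)\,a_n\wto(1+|v|)(1+|w|)\,a .
\]
As $|v_i-w_i|\le(1+|v|)(1+|w|)$, we get $|v_i-w_i|\,a_n\wto|v_i-w_i|\,a$.

The integral of $1-\theta_{n,i}$ over any bounded set is $O(1/n)$. By equi-integrability and tightness, $(1-\theta_{n,i})|v_i-w_i|\,a_n\to0$ in $L^1(E_\lambda\times\R^{2d})$. This proves the first limit. The second follows by composing with $\Sigma_i$.
\end{proof}

\begin{lem}\label{ident}
As $K\to\infty$, $q_K^\pm$ increases to $Q^\pm(f)$ almost everywhere. Moreover, there is $\Phi\in L^1_\loc$ such that $q_K^\pm\le(1+g_K)\Phi$ for all $K$.
\end{lem}

\begin{proof}
Monotonicity in $K$ is clear. On $E_\lambda\times\R^d$, Lemma \ref{coll} shows that $Q^\pm(f)-q_K^\pm$ is the weak limit of $\1_{f_n\ge K}Q_n^\pm$. The set where $f_n\ge K$ has measure at most $C_\lambda/K$ there, and $\{Q_n^\pm\}$ is equi-integrable. Hence $Q^\pm(f)-q_K^\pm\to0$ in $L^1(E_\lambda\times\R^d)$. Since $\lambda$ is arbitrary, the first claim follows.

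By Part 4 of Lemma \ref{trunc}, applied at each $v$, and dominated convergence, $\nu(f_n)\to\nu(f)$ strongly in $L^1_\loc$. Therefore $(f_n\wedge K)\,\nu(f_n)\wto g_K\,\nu(f)$. Along a subsequence, $\delta_n$ converges weakly-$*$ to a finite measure. Let $\bar\delta\in L^1$ be the density of its absolutely continuous part. Pass to the limit in \eqref{dom} with $\Lambda=2$, and take absolutely continuous parts. This gives
\[
q_K^\pm\le2g_K\,\nu(f)+\bar\delta/\log2\qquad\text{almost everywhere.}
\]
We may thus take $\Phi=2\nu(f)+\bar\delta/\log2$.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $f$ be given by Lemma \ref{trunc}, and let $\beta\in C^1$ satisfy $(1+k)|\beta'(k)|\le C$. By the chain rule,
\[
\T\beta(g_K)=\beta'(g_K)\,(q_K^+-q_K^-).
\]
By Lemma \ref{ident}, the right side is dominated by $2C\Phi$ and converges almost everywhere to $\beta'(f)Q(f)$. The same lemma gives $Q^\pm(f)\le(1+f)\Phi$. Since $g_K\to f$ in $C([0,T];L^1)$ and $g_K(0)=f_0\wedge K$, the function $f$ is a renormalized solution with datum $f_0$.

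Part 1 follows from \eqref{margn} and the weak convergence of $f_n(t)$.

For Part 2, note that a line $t\mapsto y+tu$ spends time at most $2R/|u|$ in $[-R,R]$. Hence \eqref{margn} gives, for all $L\ge0$ and all $j$,
\[
\int_0^\infty\!\!\int_{|x|\le R}\int_{|v_j|>L}|v_j|^3f_n\,dv\,dx\,dt\le2R\iint_{|v_j|>L}v_j^2\,(f_0+G)\,dx\,dv .
\]
The right side is finite, is independent of $n$, and tends to zero as $L\to\infty$. The same bound holds for $f$, by Part 1. Moreover,
\[
|v|^3\1_{v\notin[-L,L]^d}\le d^{3/2}\sum_j|v_j|^3\1_{|v_j|>L}.
\]
So large velocities contribute uniformly little to the moments of order at most three, locally in $(t,x)$. Each $\xi$ in \eqref{local} is a sum of functions of a single component. By \eqref{sym}, $f_n$ therefore satisfies \eqref{local}, and we may pass to the limit in it.

For Part 3, recall that $H$ is weakly lower semicontinuous on sets with bounded second moments, so $H(f(t))\le\liminf H(f_n(t))$. Together with \eqref{tangent}, this gives $f(t)\log f(t)\in L^1$. The function $e$ is convex, lower semicontinuous and homogeneous of degree one. Lemma \ref{coll} thus gives
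\[
\int_{E_\lambda\cap\{s\le t\}}D(f)\,dx\,ds\le\liminf_{n\to\infty}\int_0^t\!\!\int D_n\,dx\,ds .
\]
Let $\lambda\to\infty$ and use \eqref{Hn}. \qed

\subsection{Proof of Theorem \ref{thm2}}

\emph{Integrability.} By Lemma \ref{coll} and Proposition \ref{count}, the integral of $Q^\pm(f)$ over $E_\lambda\times\R^2$ is at most $2MN+(1+4M^2)\Hc$. Letting $\lambda\to\infty$ proves \eqref{main}.

Lemma \ref{ident} now shows that $q_K^\pm\to Q^\pm(f)$ in $L^1((0,\infty)\times\R^4)$. Passing to the limit in Part 3 of Lemma \ref{trunc}, we obtain
\begin{equation}\label{mild}
f^\#(t)=f_0+\int_0^tQ(f)^\#(s)\,ds\qquad\text{in }L^1(\R^4).
\end{equation}
Thus $f$ solves \eqref{B} in the sense of distributions, and $f^\#(t)$ converges in $L^1$ as $t\to\infty$.

\medskip
\emph{The entropy identity.} Choose $\eta\in(0,\frac12)$ with $\frac{1+2\eta}{1-2\eta}=p$. By \eqref{mild} and Part 1 of Theorem \ref{thm1}, Proposition \ref{rows} applies to $f$ itself, with $q=Q(f)$. On the set where $ab>0$, put $\lambda_j=\log(B_j/A_j)$. By \eqref{corner} and \eqref{roweta},
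\begin{equation}\label{expint}
\int_{ab>0}\sqrt{ab}\;e^{\eta|\lambda_j|}\,d\pi_j\le\int\Big(A_j^{\frac12+\eta}B_j^{\frac12-\eta}+A_j^{\frac12-\eta}B_j^{\frac12+\eta}\Big)\,d\pi_j<\infty .
\end{equation}
Part 3 of Theorem \ref{thm1} also gives $\int e(a,b)\,d\pi<\infty$ on bounded time intervals. In particular, the set where exactly one of $a,b$ vanishes is $\pi$-null.

Let $\ell_K(k)=\max(-K,\min(\log k,K))$ and $\beta_K(k)=\int_0^k\ell_K$. The function $\ell_K$ is bounded and $Q^\pm(f)\in L^1$. So \eqref{mild}, the chain rule and \eqref{sym} give
\begin{equation}\label{HK}
\iint\beta_K(f(t))\,dx\,dv-\iint\beta_K(f_0)\,dx\,dv=-\frac14\int_{s\le t}(b-a)\,\Delta_K\,d\pi ,
\end{equation}
where
\[
\Delta_K=\ell_K(f(w_1,v_2))+\ell_K(f(v_1,w_2))-\ell_K(f(v_1,v_2))-\ell_K(f(w_1,w_2)).
\]
We have $|\beta_K(k)|\le k(1+|\log k|)$ and $\beta_K(k)\to k\log k-k$. Since mass is conserved, the left side of \eqref{HK} tends to $H(f(t))-H(f_0)$. On the right, $(b-a)\Delta_K\to e(a,b)$ for $\pi$-almost every point. It remains to dominate this integrand on the set where $ab>0$.

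Set $r=|\log(b/a)|$ and
\[
\sigma=\log\frac{f(w_1,v_2)}{f(v_1,v_2)},\qquad \tau=\log\frac{f(w_1,w_2)}{f(v_1,w_2)} .
\]
Then $\sigma-\tau=\log(b/a)$ and $\sigma+\tau=\lambda_1$. As $\ell_K$ is a $1$-Lipschitz function of $\log k$,
\[
|\Delta_K|\le|\sigma|+|\tau|=\max(r,|\lambda_1|).
\]
Pairing the four corners in the other way gives $|\Delta_K|\le\max(r,|\lambda_2|)$.

Fix $j\in\{1,2\}$. If $|\lambda_j|\le r/\eta$, then $|b-a|\,|\Delta_K|\le e(a,b)/\eta$. Otherwise $r<\eta|\lambda_j|$, and
\[
|b-a|\,|\Delta_K|\le2\sqrt{ab}\,\sinh(r/2)\,|\lambda_j|\le\sqrt{ab}\;e^{\eta|\lambda_j|/2}\,|\lambda_j|\le\frac2\eta\sqrt{ab}\;e^{\eta|\lambda_j|}.
\]
In both cases
\[
|b-a|\,|\Delta_K|\le\frac1\eta\,e(a,b)+\frac2\eta\sqrt{ab}\;e^{\eta|\lambda_j|}.
\]
By \eqref{expint}, the right side is $\pi_j$-integrable over $\{s\le t\}$, and it does not depend on $K$. Apply dominated convergence separately for $\pi_1$ and $\pi_2$. The right side of \eqref{HK} then tends to $-\int_0^t\!\int D(f)\,dx\,ds$, which proves \eqref{Heq}. \qed

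\end{document}
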